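\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Positivity in the Laurent phenomenon: beyond binomial exchanges}
\author{Claude}
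\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Laurent positivity, and construct a positive basis containing all cluster monomials, for exchange relations of arbitrary degree with any number of terms. The hypotheses are positivity and a coprimality condition at one seed. Without the latter the conclusion can fail, even if the exchange polynomials of every seed are positive.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the signs of the coefficients in the Laurent phenomenon. Start with a \emph{cluster} of $n$ variables, and repeatedly replace one variable $x$ by a new one $x'$ according to a rule $xx'=P$, where the \emph{exchange polynomial} $P$ involves the other $n-1$ variables. Fomin and Zelevinsky proved that, if the exchange polynomials evolve suitably, all the resulting variables are Laurent polynomials in the original ones. They did so for cluster algebras, where $P$ is a binomial, by way of a theorem allowing any number of terms \cite[Theorems 3.1 and 3.2]{CA1}. Lam and Pylyavskyy \cite{LP} later found a mutation rule that propagates arbitrary irreducible exchange polynomials from a single seed. Their \emph{LP algebras} also have the Laurent property.

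Here is a typical example. Take the initial relations
\begin{equation}\label{eq:example}
x_1x_1'=A_1+x_2+x_3^2,\quad x_2x_2'=A_2+x_3+x_1^2,\quad x_3x_3'=A_3+x_1+x_2^2,
\end{equation}
where the $A_i$ are indeterminates. Exchanging $x_2$ and then $x_1$ produces
\[
x_1'x_2'-x_1=\frac{(A_1+x_3^2)(A_2+x_3+x_1^2)+x_2(A_2+x_3)}{x_1x_2}\,.
\]
Later steps divide by such numerators and remove polynomial factors from the exchange polynomials. It is therefore not clear that either the variables or the exchange polynomials keep nonnegative coefficients.

For cluster algebras, positivity was conjectured in \cite{CA1}. It was proved by Lee and Schiffler \cite{LS} in the skew-symmetric case, and by Gross, Hacking, Keel and Kontsevich \cite{GHKK} in the skew-symmetrizable case. Sign-skew-symmetric matrices are treated in \cite{HuL,LiP}. Beyond binomials, positivity was predicted for various families in \cite{FZL,LP}. Burcroff, Lee and Mou \cite{BLM} proved it for generalized cluster algebras, where the exponents of each exchange polynomial lie on a line. Glew \cite{Glew} proved it for graph LP algebras, whose initial exchange polynomials $A_i+\sum_{i\to j}x_j$ are linear, and Glew and Pylyavskyy \cite{GP} proved that cluster monomials multiply positively there. Fei \cite{Fei} constructed valuatively independent bases, containing the cluster monomials, for all upper LP algebras. He also identified cluster monomials with theta functions when the algebra is recovered from its mirror. For exchange polynomials with fixed supports and constant terms $1$, he showed that his recovery condition holds for only finitely many choices of coefficients.

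Our main result, Theorem~\ref{th:main}, restricts neither the rank, nor the degrees, nor the number of terms. The following is a special case.

\smallskip
\emph{Let $R_1,\dots,R_n$ be arbitrary polynomials in $x_1,\dots,x_n$ with nonnegative integer coefficients, $R_i$ not involving $x_i$. In the LP algebra with initial exchange polynomials $A_i+R_i$, with suitably chosen signs, every cluster variable is a Laurent polynomial with nonnegative coefficients in every cluster. All cluster monomials belong to one basis with nonnegative structure constants.}
\smallskip

This covers \eqref{eq:example} and all graph LP algebras. In general we only need one seed that is positive and \emph{admissible}, an explicit condition which for binomials follows from acyclicity and coprimality. The theorem applies to every torus chart with regular coordinates, whether or not it can be reached by mutations.

One would like to say simply that an LP algebra is positive as soon as all of its exchange polynomials are. We show that this is false (Theorem~\ref{th:counter}). On the other hand, we do not settle positivity for non-admissible seeds with independent coefficients. In particular, we do not prove it for every pattern allowed in \cite[Theorem~3.2]{CA1}, and we do not reprove it for cluster algebras without an acyclic seed.

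The proof interprets each coefficient as the number of solutions of a system of congruences for polynomials in one variable, similar in form to Bethe ansatz equations. The idea of obtaining positivity from naive counts of non-archimedean curves is due to Keel and Yu \cite{KY}, and Fei \cite{Fei} expresses their counts by polynomial congruences in order to compute the mirror of an LP algebra. Our congruences compute elements of the LP algebra itself. The key point is that all the terms of an exchange polynomial share \emph{one} congruence, so that the counts are attached directly to monomials in its coefficients. The resulting series behave like the theta functions of \cite{GHKK}, and we adapt to them the tautness argument of Cheung, Magee, Mandel and Muller \cite{CMMM}. No earlier positivity theorem and no results on scattering diagrams are used.

Section~\ref{sec:def} sets up the definitions. Section~\ref{sec:main} states the main theorem and derives it from a more general result on bases. The congruences are studied in Sections~\ref{sec:roots} and~\ref{sec:walls}, and the basis is constructed in Section~\ref{sec:basis}. Section~\ref{sec:counter} contains the counterexample.

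\section{Main definitions}\label{sec:def}

Let $\bx=(x_1,\dots,x_n)$ be indeterminates over $\RR$. We call a Laurent polynomial or series \emph{positive} if all its coefficients are nonnegative.

\begin{definition}
A \emph{positive seed} is a tuple $(P_1,\dots,P_n)$ of nonzero positive polynomials in $\bx$ such that $P_i$ does not involve $x_i$. Put $x_i'=P_i/x_i$. Following \cite{BFZ}, we attach to the seed its \emph{lower} and \emph{upper bounds}
\[
\cA=\RR[x_1,x_1',\dots,x_n,x_n']\ \subset\ 
\cU=\bigcap_{i=1}^n\RR[x_i,\,x_i',\,x_j^{\pm1}\ (j\ne i)].
\]
\end{definition}

Thus a Laurent polynomial lies in $\cU$ if and only if, for all $i$ and all $d>0$, its coefficient of $x_i^{-d}$ is divisible by $P_i^d$. Equivalently, it remains Laurent when any one $x_i$ is exchanged for $x_i'$.

We allow $P_i=1$, and then call $x_i$ \emph{frozen}; it is invertible in $\cA$. Indeterminate coefficients, such as the $A_i$ in \eqref{eq:example}, will be regarded as frozen variables.

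\begin{definition}\label{def:adm}
A seed is \emph{admissible} if, for every set $J$ of at least two indices, the polynomials $P_j|_{x_J=0}$, $j\in J$, are not all zero and have no common non-unit factor in $\RR[x_k^{\pm1}:k\notin J]$. Here $x_J=0$ means that $x_j=0$ for all $j\in J$.
\end{definition}

The condition is automatic when $J$ contains a frozen index.

\begin{example}\label{ex:const}
Suppose that each non-frozen $P_i$ equals $A_i+R_i$, where the $A_i$ are distinct frozen variables occurring in no $R_j$. A common factor in Definition~\ref{def:adm} cannot involve $A_j$, so it divides the coefficient $1$ of $A_j$. Hence the seed is admissible.
\end{example}

\begin{example}
An acyclic seed of a cluster algebra, with pairwise coprime exchange binomials, is admissible. If $J$ spans no arrow, this is coprimality. Otherwise choose a non-isolated sink $j$ of the graph induced on $J$. Then $P_j|_{x_J=0}$ is a monomial.
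\end{example}

The next statement is due to Berenstein, Fomin and Zelevinsky \cite{BFZ} for binomials. For LP seeds it is due to Fei \cite[\S1.2]{Fei}, who also shows that admissibility is necessary for $\cA=\cU$ when the exchange relations define a domain. We include the short proof.

\begin{proposition}\label{pr:ci}
For an admissible seed, $\cA$ is the complete intersection defined by the relations $x_ix_i'=P_i$, and $\cA=\cU$.
\end{proposition}

\begin{proof}
Let $Y$ be the subscheme of affine $2n$-space defined by these $n$ relations. The locus in $Y$ where $x_j=0$ exactly for $j\in J$ is the product of an affine space of dimension $|J|$ and the zero set of the $P_j|_{x_J=0}$, $j\in J$, in a torus of dimension $n-|J|$. It is a torus of dimension $n$ for $J=\emptyset$. Its dimension is at most $n-1$ for $|J|=1$, and at most $n-2$ for $|J|\ge2$. So $Y$ is an irreducible, generically reduced complete intersection. It is therefore Cohen--Macaulay and integral, and $Y=\Spec\cA$. A Cohen--Macaulay domain is the intersection of its localizations at primes of height one. Each such prime contains at most one $x_i$, so each such localization contains $\cU$.
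\end{proof}

\begin{definition}
A \emph{chart} of $\cA$ is an $n$-tuple $\by=(y_1,\dots,y_n)$ of nonzero elements of $\cA$ such that $\cA\subset\RR[y_1^{\pm1},\dots,y_n^{\pm1}]$.
\end{definition}

The elements of a chart generate the field $\RR(\bx)$, so they are algebraically independent.

By an \emph{order} we mean a translation-invariant total order on $\ZZ^n$. A family of nonzero Laurent polynomials in $\by$ is \emph{separated in} $\by$ if, for every order, its members have pairwise distinct least exponents. This is a form of valuative independence \cite{CMMM}. A separated family is linearly independent.

\section{The positivity theorem}\label{sec:main}

\begin{theorem}\label{th:main}
For an admissible positive seed, the algebra $\cA=\cU$ has a basis $\cB$ with nonnegative structure constants such that the following holds for every chart $\by$, after changing the signs of some of the $y_j$.
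\begin{enumerate}
\item Every monomial $\by^m$, $m\in\ZZ_{\ge0}^n$, is a positive multiple of an element of $\cB$.
\item Every element of $\cB$ is a positive Laurent polynomial in $\by$.
\end{enumerate}
In particular, each element of each chart is a positive Laurent polynomial in every other chart.
\end{theorem}

In an LP algebra, cluster variables and exchange polynomials are defined only up to units of the coefficient ring, so a choice of signs is unavoidable.

\begin{corollary}\label{cor:LP}
Consider an LP algebra over a polynomial ring $S=\ZZ[A_1,\dots,A_r]$. Suppose that one of its seeds, with the $A_i$ adjoined as frozen variables, is positive and admissible. Then, with a suitable choice of signs, all exchange polynomials are positive, and each cluster variable is a Laurent polynomial in every cluster with coefficients in $\ZZ_{\ge0}[A_1,\dots,A_r]$.
\end{corollary}

\begin{proof}
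By \cite[Theorem~5.1]{LP}, each cluster variable is a Laurent polynomial over $S$ in every cluster. Moreover, $x_i'$ is the product of the variable obtained by mutation at $i$ and a monomial in the other initial variables. Hence all cluster variables lie in $\cU=\cA$, and each cluster, together with the $A_i$, is a chart. Apply Theorem~\ref{th:main}. Up to a monomial, an exchange polynomial is the Laurent expansion of a cluster variable in an adjacent cluster, so it is positive too.
\end{proof}

The same argument applies to any other exchange pattern that has the Laurent property and an admissible positive seed. The statement in the introduction follows by Example~\ref{ex:const}.

We shall deduce Theorem~\ref{th:main} from a result that requires no admissibility.

\begin{theorem}\label{th:basis}
For every positive seed there is a family $\cB=(b_g)_{g\in\ZZ^n}$ of positive Laurent polynomials in $\bx$ such that:
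\begin{enumerate}
\item $\cB\subset\cU$, and $\cB$ contains $1$ and all $x_i$ and $x_i'$;
\item each product $b_gb_{g'}$ is a finite nonnegative linear combination of $\cB$;
\item $\cB$ is separated in $\bx$.
\end{enumerate}
\end{theorem}

The deduction rests on the following lemma.

\begin{lemma}\label{lem:chart}
Let the seed be admissible. A family in $\cA$ that is separated in $\bx$ is separated in every chart $\by$.
\end{lemma}

\begin{proof}
Up to sign, $\bigwedge dx_i/x_i$ is the residue form of the complete intersection in Proposition~\ref{pr:ci}. So it has no zeros or poles on the smooth locus of $\Spec\cA$, which contains the open torus $\Spec\RR[\by^{\pm1}]$. Consequently
\[
\det\Bigl(\frac{y_j}{x_i}\frac{\partial x_i}{\partial y_j}\Bigr)=\lambda\,\by^r
\qquad(\lambda\in\RR^\times,\ r\in\ZZ^n).
\]
Fix an order. The least exponent in $\by$ extends to a valuation of $\RR(\by)$. Let $m_i=(m_{ij})_j$ be the valuation of $x_i$. The $(i,j)$ entry above differs from $m_{ij}$ by an element of positive valuation. Thus $r\succeq0$. This holds for the opposite order as well, so $r=0$ and $\det(m_{ij})=\lambda\ne0$.

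The map $M:p\mapsto\sum p_im_i$ is therefore injective, and our order pulls back under $M$ to an order. If $p$ is the least exponent of $F\in\cA$ in $\bx$ for the latter, then $M(p)$ is the least exponent of $F$ in $\by$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Proposition~\ref{pr:ci}, the family $\cB$ of Theorem~\ref{th:basis} is a basis of $\cA$. Write $\by^m=\sum\alpha_gb_g$. By Lemma~\ref{lem:chart}, the least terms in $\by$ cannot cancel, so all exponents of every $b_g$ with $\alpha_g\ne0$ are $\succeq m$. The opposite order shows that they are also $\preceq m$. Hence $\by^m$ is proportional to some $b_g$; compare \cite{Fei}. Choose signs so that each $y_j$ is a positive multiple of an element of $\cB$. Then every $\by^m$ is positive in $\bx$, which gives (1).

Part (2) follows as in \cite{HL}. For $b\in\cB$ and suitable $m$, the product $b\,\by^m$ is a polynomial in $\by$. By (1), its coefficients agree, up to positive factors, with its coordinates in the basis $\cB$. These are nonnegative by Theorem~\ref{th:basis}(2).
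\end{proof}

The next three sections prove Theorem~\ref{th:basis}.

\section{Congruences: the roots}\label{sec:roots}

Until the last step of Section~\ref{sec:basis}, we assume that $n\ge2$ and that all constant terms are equal to $1$:
\[
P_i=1+\sum_{a\in T_i}u_ax^{\mu_a},\qquad u_a>0,\quad \mu_a\in\ZZ_{\ge0}^n\setminus\{0\}.
\]
Let $T$ be the disjoint union of the $T_i$. For $\bk=(k_a)\in\ZZ_{\ge0}^T$, put $|\bk|=\sum k_a$, $\mu(\bk)=\sum k_a\mu_a$ and $u^\bk=\prod u_a^{k_a}$. For $m\in\ZZ^n$, put $|m|=\sum m_i$. Note that $|\bk|\le|\mu(\bk)|$. The unit vectors of $\ZZ^n$ are denoted by $e_i$.

Let $K$ be an algebraically closed field of characteristic zero, complete for a surjective valuation $v:K^\times\to\RR$ that is trivial on $\QQ$. A \emph{background} is an $n$-tuple of rational functions, written in vector notation as
\[
\phi(z)=c\prod_w(z-w)^{m(w)},\qquad c\in(K^\times)^n,\quad m(w)\in\ZZ^n,
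\]
where $w$ runs over a finite set of \emph{punctures} in $K$. A \emph{configuration of type} $\bk$ is a family of monic polynomials $s_a(z)$, $a\in T$, of degrees $k_a$, with no roots at the punctures. Roots are listed with multiplicity, and different $s_a$ may share roots. A root $p$ of $s_a$, $a\in T_i$, has \emph{color} $i$ and \emph{exponent} $m(p)=\mu_a$. Put
\[
h=(h_1,\dots,h_n)=\phi\prod_{a\in T}s_a^{\mu_a},\qquad S_i=\prod_{a\in T_i}s_a .
\]
We shall count the solutions of the system
\begin{equation}\label{eq:cong}
h_i\equiv1\pmod{S_i},\qquad i=1,\dots,n.
\end{equation}
Taking coefficients of remainders turns \eqref{eq:cong} into $|\bk|$ equations in the $|\bk|$ coefficients of the $s_a$. Solutions are always counted with their scheme-theoretic multiplicities.

We need the following standard form of conservation of number. Analytic spaces are understood in the sense of Berkovich \cite{Ber}.

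\begin{lemma}\label{lem:cons}
Let $B$ be a connected affinoid domain in an affine space over $K$. Let $Z$ be defined by $k$ analytic equations in an open subset of $B\times\mathbb A^k$. If $Z$ is compact, then $Z\to B$ is finite and flat. In particular, all fibers have the same finite length.
\end{lemma}

\begin{proof}
The morphism is compact and has no boundary, so it is proper. Its fibers are proper and lie in affine space, so they are finite. A proper morphism with finite fibers is finite \cite[\S3.3]{Ber}. Thus $Z$ is a local complete intersection of the same dimension as the regular space $B$, which implies flatness.
\end{proof}

Our base $B$ will be either the closed unit disc or the set of $c$ with $v(c)$ in a compact convex polytope of rational slopes. The open subset will be specified by placing the roots in given open domains. To check compactness, we confine the roots to compact subdomains. For this purpose we use only that a solution is \emph{balanced}, meaning that
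\[
v(h_i(p))=0\quad\text{for every root $p$ of color $i$.}
\]
All our estimates on balanced configurations remain valid over complete algebraically closed extensions of $K$, so they apply to all analytic points.

For a configuration, a point $w\in K$ and $\rho\in\RR$, set
\begin{equation}\label{eq:X}
X(w,\rho)=v(c)+\sum_q\min\bigl(\rho,v(q-w)\bigr)\,m(q)\ \in\RR^n,
\end{equation}
where $q$ runs over all punctures and roots. This vector depends only on the closed disc $v(z-w)\ge\rho$, which we denote by $(w,\rho)$. Suppose that the open disc $v(z-w)>\rho$ contains at least one root and no puncture. We then call the collection of all roots in it a \emph{bunch attached at} $(w,\rho)$.

All hyperplanes below pass through the origin. Define finite sets $\cH_1\subset\cH_2\subset\cdots$ of rational hyperplanes in $\RR^n$ as follows. The set $\cH_1$ consists of the coordinate hyperplanes. To obtain $\cH_k$, adjoin to $\cH_{k-1}$ one rational hyperplane containing $(H\cap H')+\RR\mu(\bl)$, for each pair $H\ne H'$ in $\cH_{k-1}$ and each $\bl$ with $|\bl|=k$.

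\begin{lemma}\label{lem:bunch}
In a balanced configuration, let a bunch of type $\bl$ be attached at $(w,\rho)$. Then $X(w,\rho)$ and $\mu(\bl)$ lie in a common hyperplane of $\cH_{|\bl|}$. Moreover, $X_i(w,\rho)\le0$ for each color $i$ present in the bunch.
\end{lemma}

\begin{proof}
We may take $w$ to be any root in the bunch; let $i$ be its color. As $\rho'$ increases from $\rho$ to $\infty$, the function $X_i(w,\rho')$ is nondecreasing and tends to $v(h_i(w))=0$. This proves the second claim.

For the first, let $\rho'$ be the minimum of $v(q-w)$ over the bunch. Between $\rho$ and $\rho'$, the point $X(w,\cdot)$ moves with velocity $\mu(\bl)$. If $\rho'=\infty$, the $i$th coordinates of both $\mu(\bl)$ and $X(w,\rho)$ must vanish. Otherwise the bunch splits into at least two smaller bunches attached at $(w,\rho')$. Induction provides a hyperplane for each of them. If these hyperplanes coincide, their common value will do. If two of them, $H$ and $H'$, differ, then $(H\cap H')+\RR\mu(\bl)$ contains both vectors.
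\end{proof}

A point or affine line in $\RR^n$ is \emph{generic} if it lies in no rational hyperplane. A point is \emph{subgeneric} if it lies in exactly one. Every point of a generic line with rational direction $m$ is generic or subgeneric, since otherwise the line would lie in a proper rational subspace $(H\cap H')+\RR m$.

For the rest of this section, let
\[
\phi=cz^g,\qquad Q=v(c),\qquad m=g+\mu(\bk),\qquad \bk\ne0,
\]
with $0$ as the only puncture.

\begin{lemma}\label{lem:finite}
Suppose that $Q+\RR m$ lies in no rational hyperplane. The valuations of the roots of balanced configurations of type $\bk$ belong to a finite set depending only on $Q$, $g$ and $\bk$. If $\rho$ is the least valuation of a root in such a configuration, then $Q+\rho m$ has a nonpositive coordinate and lies in a hyperplane $H\in\cH_{|\bk|}$ with $m\notin H$.
\end{lemma}

\begin{proof}
The roots of valuation $\rho$ form bunches attached at $(0,\rho)$, and $X(0,\rho)=Q+\rho m$. Lemma~\ref{lem:bunch} gives the last assertion; we have $m\notin H$ by the hypothesis. So $\rho$ has finitely many possible values.

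The point $X(0,\rho)$ is subgeneric. Hence the total type $\bl$ of these bunches satisfies $\mu(\bl)\in H$. Beyond $\rho$, the path $X(0,\cdot)$ has velocity $m-\mu(\bl)\notin H$, so it again follows a generic line. Repeat the argument for the next valuation. There are at most $|\bk|$ steps, each with finitely many possibilities.
\end{proof}

Under the hypothesis of Lemma~\ref{lem:finite}, let $N_Q(g,\bk)$ be the number of solutions of \eqref{eq:cong} whose roots all have positive valuation. By Lemma~\ref{lem:cons}, it is finite and depends on $c$ only through $Q$. Put $N_Q(g,0)=1$. Dividing all the roots by $\lambda$ replaces $c$ by $c\lambda^m$. Therefore
\begin{equation}\label{eq:scale}
N_{Q+\rho m}(g,\bk)=\#\{\text{solutions whose roots all have valuation}>\rho\}.
\end{equation}

\begin{lemma}\label{lem:regions}
Cut $\RR^n$ into open regions by those hyperplanes of $\cH_{|\bk|}$ that do not contain $m$. As a function of the generic point $Q$, the number $N_Q(g,\bk)$ is constant on each region, and is zero on the region containing $m$. It is also constant on $\RR_{>0}^n$.
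\end{lemma}

\begin{proof}
For generic $Q$, the $c_i$ are algebraically independent over $\QQ$, and the valuation of an element of $\QQ[c]$ is the least valuation of its monomials. By Lemmas~\ref{lem:finite} and~\ref{lem:cons}, all the solutions of type $\bk$ form a finite scheme. It is defined over $\QQ(c)$, independently of $Q$.

Write $\prod s_a=z^k+\sigma_1z^{k-1}+\dots+\sigma_k$, so that $\sigma_k\ne0$. The least valuation of a root is $\min_jv(\sigma_j)/j$. Consider the polynomial
\[
\prod_{\text{solutions}}\Bigl(Y-\sum_{j=1}^k\xi^j\sigma_j^{k!/j}\Bigr)\ \in\ \QQ(c)[\xi][Y],
\]
and extend $v$ to polynomials in $\xi$ by taking the minimum over coefficients. The valuations of the nonzero coefficients in $Y$ extend to continuous functions of $Q\in\RR^n$. So do the slopes of the Newton polygon. Hence the least root valuations of the various solutions, listed in increasing order, extend to continuous functions $\rho_1,\rho_2,\dots$ on $\RR^n$.

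The number $N_Q(g,\bk)$ counts the indices $s$ with $\rho_s(Q)>0$. By Lemma~\ref{lem:finite} and continuity, $Q+\rho_s(Q)m$ never lies in a region or in $\RR_{>0}^n$. Thus $\rho_s$ has no zero in any of these connected sets. Finally, if $Q$ is in the region containing $m$, then so is $Q+\RR_{\ge0}m$, and all $\rho_s(Q)$ are negative.
\end{proof}

\begin{definition}
For $g\in\ZZ^n$ and generic $Q$, define the positive series
\[
\vt_{g,Q}=\sum_\bk N_Q(g,\bk)\,u^\bk x^{g+\mu(\bk)}\ \in\ x^g\,\RR[[\bx]].
\]
Its common value for $Q\in\RR_{>0}^n$ is denoted by $\vt_g$.
\end{definition}

\begin{lemma}\label{lem:poly}
Each $\vt_g$ is a Laurent polynomial. Also $\vt_0=1$, $\vt_{e_i}=x_i$ and $\vt_{-e_i}=x_i'$.
\end{lemma}

\begin{proof}
Take a solution counted by $N_Q(g,\bk)$, where $Q\in\RR^n_{>0}$, and let $d=\max(-g_i,0)$. The monic polynomial $S_i$ divides the polynomial $z^d(1-h_i)$. Both have coefficients in the valuation ring, and the latter reduces to $z^d$ modulo the maximal ideal. So $\deg S_i\le d$. This proves everything except the last equality. For $g=-e_i$, a nonempty solution has a single root, of color $i$. For each $a\in T_i$, the equation for this root is $c_i/p=1$, with one simple solution.
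\end{proof}

\section{Congruences: the walls}\label{sec:walls}

Fix a subgeneric point $Q^*$. Let $H$ be its hyperplane, and let $\nu$ be a primitive integral linear form vanishing on $H$. By Lemma~\ref{lem:regions}, each coefficient of $\vt_{g,Q}$ is constant near $Q^*$ on either side of $H$. Let $\vt_{g,+}$ and $\vt_{g,-}$ be the coefficientwise limits from the sides $\nu>0$ and $\nu<0$.

\begin{proposition}\label{pr:wall}
There is a positive series $f=f_{Q^*}\in\RR[[\bx]]$, with constant term $1$ and all exponents in $H$, such that the automorphism
\[
x^m\mapsto x^mf^{\nu(m)}
\]
of $\RR[[\bx]][\bx^{-1}]$ takes $\vt_{g,+}$ to $\vt_{g,-}$ for every $g$. Each coefficient of $f$ is unchanged when $Q^*$ is replaced by a sufficiently close subgeneric point of $H$. If $Q^*_i=0$ and all other coordinates of $Q^*$ are positive, then $f=P_i$.
\end{proposition}

The proof occupies the rest of this section. We begin with a way of decoupling the system \eqref{eq:cong}, which we call \emph{contraction} of an open disc $\Delta$ with center $w$.

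Consider configurations having roots of type $\bl'$ in an open domain inside $\Delta$, and the remaining roots in an open domain disjoint from $\Delta$. Factor $s_a=s_a's_a''$ and $S_i=S_i'S_i''$ accordingly. The factors are coprime, so we may use their coefficients as unknowns. Then \eqref{eq:cong} splits into \emph{inner} congruences modulo $S_i'$ and \emph{outer} congruences modulo $S_i''$. For $v(t)\ge0$, deform them as follows, with $q$ denoting a root or puncture:
\begin{itemize}
\item in the inner congruences, replace each factor $z-q$ of $h$ with $q\notin\Delta$ by $w+t(z-w)-q$;
\item in the outer congruences, replace each factor $z-q$ of $h$ with $q\in\Delta$ by $z-w-t(q-w)$.
\end{itemize}
For $p\in\Delta$ and $q\notin\Delta$ we have $v(w+t(p-w)-q)=v(p-q)$. So every solution of the deformed system is balanced in the original sense. If the balanced configurations in our domains lie in a compact subset, Lemma~\ref{lem:cons} shows that the counts at $t=1$ and $t=0$ agree.

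At $t=0$, the outer system does not involve the inner unknowns. It sees the contents of $\Delta$ as one puncture at $w$, carrying the sum of their exponents. The inner system sees the exterior only through a new constant $c'$ in place of $c$. In each application below, the inner solutions are finite and flat, of constant degree, over the domain of possible $c'$. The total count is then the product of the inner and outer counts.

Next we count solutions near the wall. Fix a bound $k$ on the size of all types. Choose a closed cube $V$ centered at $Q^*$ whose double meets no hyperplane of $\cH_k$ other than $H$. Let $v(c)\in V$. We use the following backgrounds and domains for the roots:
\begin{align}
\phi&=cz^m, & &|v(z)|<\eps;\label{eq:ann}\\
\phi&=cz^{m_1}(z-1)^{m_2}, & &|v(z)|<\eps,\quad v(z-1)<\eps.\label{eq:pants}
\end{align}
The \emph{skeleton} consists of the discs $(0,\rho)$ with $|\rho|<\eps$, together with the discs $(1,\rho)$ with $0\le\rho<\eps$ in the second case. The roots are partitioned into bunches attached along the skeleton.

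For small $\eps$, the map $X$ sends the skeleton into the double of $V$. By Lemma~\ref{lem:bunch}, each of these bunches in a balanced configuration has total exponent in $H$, and is attached at a point where $\nu(X)=0$. Along the skeleton, a bunch contributes to \eqref{eq:X} a multiple of its total exponent. So it does not affect $\nu(X)$. We conclude that
\begin{equation}\label{eq:obs}
\text{bunches are attached only where $\nu(X)$, computed from $\phi$ alone, is zero.}
\end{equation}

In the case \eqref{eq:ann}, suppose that $m\notin H$ and $v(c)\in H\cap V$. By \eqref{eq:obs}, all roots have valuation $0$. By Lemma~\ref{lem:cons}, the number $W(m,\bl)$ of solutions of type $\bl$ is finite and independent of such $c$. It vanishes unless $\mu(\bl)\in H$. Letting $k$ grow, we obtain a positive series with constant term $1$,
\[
W(m)=\sum_\bl W(m,\bl)\,u^\bl x^{\mu(\bl)}.
\]

\begin{lemma}\label{lem:power}
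There is a series $f$ such that $W(m)=f^{|\nu(m)|}$ for all $m\notin H$.
\end{lemma}

\begin{proof}
Use \eqref{eq:pants}, with $d_1=\nu(m_1)$, $d_2=\nu(m_2)$ and $d_3=-d_1-d_2$ all nonzero. Take $v(c)$ so close to $Q^*$, and $\eps$ so small, that $X$ maps the skeleton into $V$. Put $\delta=\nu(v(c))$. The skeleton has three legs, pointing towards $0$, $1$ and $\infty$. On leg $r$, at distance $\rho$ from the center, we have $\nu(X)=\delta+d_r\rho$. For $|\delta|\le\eps/2$, \eqref{eq:obs} confines the roots to a compact subdomain. Hence the number of solutions of each type is the same for $\delta<0$ and for $\delta>0$.

For $\delta\ne0$, bunches occur only on the legs with $d_r\delta<0$, at one point of each. Let $\bl_r$ be the total type on leg $r$. Contract in turn the discs $v(z)>0$, $v(z-1)>0$ and $v(z)>-\eps'$, with $\eps'>0$ very small. After translating and rescaling $z$, the system for each such leg has the form \eqref{eq:ann}, with the valuation of its constant in $H\cap V$. The three legs, when allowed, thus contribute the respective factors
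\[
W(m_1,\bl_1),\qquad W(m_2,\bl_2),\qquad W\bigl(m_1+m_2+\mu(\bl_1+\bl_2),\,\bl_3\bigr).
\]
If $d_1$ and $d_2$ have the same sign, comparing the two signs of $\delta$ gives
\begin{equation}\label{eq:mult}
W(m_1)W(m_2)=W(m_1+m_2).
\end{equation}

Let $m\notin H$ and $p\in H\cap\ZZ^n$, and put $R=W(m+p)/W(m)$. By \eqref{eq:mult}, we have $W(m+jp)=W(m)R^j$ for all $j\in\ZZ$. If $R\ne1$, take a monomial of least degree in $R-1$. Its coefficient in $W(m)R^j$ is a nonconstant affine function of $j$, contradicting positivity. So $W(m)$ depends only on $\nu(m)$. By \eqref{eq:mult} again, $W(m)=f_\pm^{|\nu(m)|}$ according to the sign of $\nu(m)$.

Finally, take $d_1=2$ and $d_2=-1$. For $\delta<0$ only the first leg contributes, giving $f_+^2$. For $\delta>0$ the other two contribute, giving $f_-f_+$. Hence $f_+=f_-$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:wall}]
Take $f$ from Lemma~\ref{lem:power}. It equals $W(m)$ for $\nu(m)=1$. So it is positive, has exponents in $H$, and has locally constant coefficients.

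Fix $g$ and $\bk$, and let $m=g+\mu(\bk)$. If $m\in H$, then $N_Q(g,\bk)$ is the same on both sides of $H$, by Lemma~\ref{lem:regions}. Let $m\notin H$, and take $\phi=cz^g$ with $v(c)=Q^*$. The line $Q^*+\RR m$ is generic, so Lemma~\ref{lem:finite} applies. For small $\eps>0$, by \eqref{eq:scale}, the number $N_{Q^*-\eps m}(g,\bk)$ counts the solutions with all root valuations nonnegative.

In such a solution, let the roots of valuation $0$ have type $\bl$. They form bunches attached at $(0,0)$, and $X(0,0)=Q^*$. Thus $\mu(\bl)\in H$, and $m'=m-\mu(\bl)$ satisfies $\nu(m')=\nu(m)$. Contract the disc $v(z)>\eps$; the required compactness is given by Lemma~\ref{lem:finite}. The new inner constant again has valuation $Q^*$. We obtain
\[
N_{Q^*-\eps m}(g,\bk)=\sum_{\bl:\ \mu(\bl)\in H}N_{Q^*+\eps m'}(g,\bk-\bl)\,W(m',\bl).
\]
For $d>0$, this says that the part of $\vt_{g,-}$ with $\nu=d$ is $f^d$ times the corresponding part of $\vt_{g,+}$. For the parts with $\nu=-d$, it says the same with the two sides interchanged. This is the required formula.

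In the situation of the last assertion, Lemma~\ref{lem:bunch} shows that all roots counted by $W(e_i)$ have color $i$. The congruence reads $c_iz\equiv1\pmod{S_i}$. It forces $\deg S_i\le1$, and has one simple solution for each $a\in T_i$. So $f=P_i$.
\end{proof}

\section{The theta basis}\label{sec:basis}

We now check that the Laurent polynomials $\vt_g$ have the properties listed in Theorem~\ref{th:basis}. The argument for products follows \cite{GHKK}.

\begin{proposition}\label{pr:prod}
Each $\vt_g$ lies in $\cU$. Each product $\vt_g\vt_{g'}$ is a finite nonnegative linear combination of the $\vt_p$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{pr:wall} on the $i$th facet of the positive orthant. The coefficient of $x_i^{-d}$ in $\vt_g$ equals $P_i^dG$ for a positive series $G$. Since $P_i^dG$ has finitely many terms and there is no cancellation, so does $G$. Thus $\vt_g\in\cU$.

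Each $\vt_{p,Q}$ is $x^p$ plus terms of higher degree. So there is a unique, possibly infinite, expansion
\[
\vt_{g,Q}\,\vt_{g',Q}=\sum_{p\in g+g'+\ZZ^n_{\ge0}}\alpha_p(Q)\,\vt_{p,Q}.
\]
The number $\alpha_p(Q)$ involves only types of size at most $k=|p-g-g'|$. It is therefore constant on the regions cut out by $\cH_k$. It does not change across a wall, because the map in Proposition~\ref{pr:wall} is a continuous ring automorphism. Hence it is independent of $Q$.

Take $Q$ close to $p$. By Lemma~\ref{lem:regions}, the monomial $x^p$ occurs in no series on the right other than $\vt_{p,Q}$. So $\alpha_p$ is a coefficient of the left-hand side, and $\alpha_p\ge0$. Now take $Q\in\RR_{>0}^n$. Each $p$ with $\alpha_p>0$ is an exponent of the Laurent polynomial $\vt_g\vt_{g'}$, so the sum is finite.
\end{proof}

The proof of the next statement adapts the method of taut broken lines from~\cite{CMMM}.

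\begin{proposition}\label{pr:sep}
The family $(\vt_g)_{g\in\ZZ^n}$ is separated in $\bx$.
\end{proposition}

\begin{proof}
We first note a monotonicity property. For $\ell\ge1$, $s>0$, and generic points $Q$ and $Q-sr$,
\begin{equation}\label{eq:mono}
\text{if $x^r$ occurs in $\vt_{g,Q}^{\,\ell}$, then it occurs in $\vt_{g,Q-sr}^{\,\ell}$.}
\end{equation}
Indeed, along the segment the coefficient of $x^r$ can change only at finitely many subgeneric points. At each of them, choose the sign of $\nu$ so that $\nu(r)>0$. The part of the series containing $x^r$ is then multiplied by the positive series $f^{\nu(r)}$, whose constant term is $1$.

Let $Q$ be generic and let $\prec$ be an order. Say that $g$ is \emph{anchored} at $(Q,m,\prec)$ if $m$ is the least exponent of $\vt_{g,Q'}$ for all generic $Q'$ near $Q$. Since $\vt_{g,Q}$ is constant on $\RR^n_{>0}$, it suffices to prove that two vectors $g,g'$ anchored at the same triple are equal. We use induction on $|m-g|+|m-g'|$. If this number is zero, then $g=m=g'$.

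Otherwise, move along the ray $Q+sm$, $s>0$. By Lemma~\ref{lem:regions}, the monomial $x^m$ eventually disappears from at least one of the two series. Let $Q^*=Q+s^*m$ be the first point where this happens. It is subgeneric. Use the notation of Proposition~\ref{pr:wall}, with $d=\nu(m)>0$, so that we arrive from the negative side. Let $\gamma$ stand for either $g$ or $g'$.

\smallskip
\emph{Step 1. For generic $Q'$ near $Q^*$ on the negative side, $m$ is the least exponent of $\vt_{\gamma,Q'}$.}
The monomial $x^m$ occurs in this series, by the choice of $Q^*$. Suppose that $x^p$ also occurs, with $p\prec m$. Then $r=(\ell-1)m+p$ is an exponent of $\vt_{\gamma,Q'}^{\,\ell}$. By \eqref{eq:mono}, it remains an exponent at the generic points $Q'-sr/\ell$. For large $\ell$ and $s$ close to $s^*$, these points are close to $Q'-s^*m$, hence lie in the given neighborhood of $Q$. There the least exponent of the $\ell$th power is $\ell m\succ r$, a contradiction.

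\smallskip
\emph{Step 2. Crossing the wall.}
By Step~1, $m$ is the least exponent of $\vt_{\gamma,-}$. The part of this series with $\nu=d$ is the product, without cancellation, of $f^d$ and the corresponding part of $\vt_{\gamma,+}$. Hence $f$ has a least exponent $\eta$, and $m'=m-d\eta$ is an exponent of $\vt_{\gamma,+}$. Note that $\eta$ does not depend on $\gamma$. We have $\eta\ne0$, since $x^m$ disappears from one of the two series. So $|m'|<|m|$. Let $L$ be the automorphism $p\mapsto p+\nu(p)\eta$ of $\ZZ^n$, so that $L(m')=m$. Define a new order by $p\prec'q\iff L(p)\prec L(q)$.

\smallskip
\emph{Step 3. For generic $Q'$ near $Q^*$ on the positive side, $m'$ is the $\prec'$-least exponent of $\vt_{\gamma,Q'}$.}
The monomial $x^{m'}$ occurs by Step~2. Suppose that $x^p$ occurs, with $p\prec'm'$, and put $r=(\ell-1)m'+p$. For large $\ell$, the ray $Q'-\RR_{>0}r$ meets $H$ at a subgeneric point close to $Q'-\nu(Q')m'/d$, hence close to $Q^*$. The series $f$ at that point still contains $x^\eta$. By \eqref{eq:mono} and Proposition~\ref{pr:wall}, $L(r)$ is an exponent of the $\ell$th power of our series just across the wall. But $L(r)\prec\ell m$, contradicting Step~1.

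\smallskip
Thus $g$ and $g'$ are both anchored at $(Q',m',\prec')$, and $g=g'$ by induction.
\end{proof}

It remains to remove the assumption on the constant terms.

\begin{proof}[Proof of Theorem~\ref{th:basis}]
Let $(P_1,\dots,P_n)$ be any positive seed. Adjoin a variable $x_0$, and apply the preceding results to the seed
\[
\tilde P_0=1,\qquad \tilde P_i=1+x_0P_i\quad(1\le i\le n).
\]
Since $h_0$ enters none of the congruences, $\vt_{g+je_0}=x_0^j\vt_g$. For a nonzero Laurent polynomial $F$, let $\tp(F)$ be the coefficient of the highest power of $x_0$. Define $b_g=\tp(\vt_g)$ for $g\in\ZZ^n$. These Laurent polynomials are positive, and by Lemma~\ref{lem:poly} they include $1$, $x_i$ and $P_i/x_i$. The coefficient of $x_i^{-d}$ in $\vt_g$ has the form $\tilde P_i^dG$, so the coefficient of $x_i^{-d}$ in $b_g$ is $0$ or $P_i^d\tp(G)$. This proves (1).

Extend a given order to $\ZZ^{n+1}$ by declaring higher powers of $x_0$ to be smaller and using the given order to break ties. Multiply each $\vt_g$ by the power of $x_0$ that makes its top degree zero. By Proposition~\ref{pr:sep}, the resulting elements have distinct least exponents. These are the least exponents of the $b_g$, which proves (3).

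Finally, $b_gb_{g'}=\tp(\vt_g\vt_{g'})$. Taking the terms of highest degree in $x_0$ in the expansion of Proposition~\ref{pr:prod} gives (2).
\end{proof}

\section{A counterexample in rank $2$}\label{sec:counter}

It is known that LP algebras need not be positive (see \cite{GP}); an exchange polynomial may itself have a negative coefficient. The following example shows that this is not the only obstruction.

\begin{theorem}\label{th:counter}
There is an LP algebra of rank $2$ over $\ZZ[w]$ in which the exchange polynomials of all seeds have coefficients in $\ZZ_{\ge0}[w]$, but the Laurent expansion of some cluster variable has coefficients of both signs.
\end{theorem}

\begin{proof}
Put $\alpha=1+w$, $\beta=1+w+w^2$ and $\gamma=1-w+w^2$. For $m\in\ZZ$, let $q_1=\alpha$, $q_4=\beta$, $q_m=1$ otherwise, and
\[
r_m=\gamma\,\alpha^{\max(|m-1|-1,\,0)}\,\beta^{\max(|m-4|-1,\,0)}.
\]
Apart from the factor $\gamma$, this is a specialization of the rank $2$ coefficient system in \cite[Section~6]{CA1}. Comparing exponents gives $q_{m-1}q_{m+1}r_m^2=r_{m-1}r_{m+1}$. Define elements $y_m$ by
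\[
y_{m-1}y_{m+1}=F_m(y_m),\qquad F_m(y)=q_my^2+r_m .
\]
Each $r_m$ contains a factor $\alpha$ or $\beta$. Since $\alpha\gamma=1+w^3$ and $\beta\gamma=1+w^2+w^4$, all the $F_m$ are positive.

We check that the pairs $(y_m,y_{m+1})$ are the clusters of an LP algebra in the sense of \cite[Section~2]{LP}. Each $F_m$ is irreducible, because $q_m$ and $r_m$ are coprime and $-r_m/q_m$ is negative at $w=1$. Each exchange polynomial involves the other variable of its cluster, so it coincides with the corresponding exchange Laurent polynomial. Finally,
\[
y^2F_{m-1}(r_m/y)=r_{m-1}y^2+q_{m-1}r_m^2=\frac{r_{m-1}}{q_{m+1}}\,F_{m+1}(y).
\]
By Gauss's lemma, $r_{m-1}/q_{m+1}$ lies in $\ZZ[w]$. It divides $q_{m-1}r_m^2$ and is coprime to $q_{m-1}$, so it divides $r_m^2$. It is therefore exactly the factor removed by LP mutation.

Now $y_0y_2=\alpha y_1^2+\gamma\beta^2$, $y_1y_3=y_2^2+\gamma\beta$ and $y_2y_4=y_3^2+\gamma\alpha$. These relations give
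\[
y_4=\frac{y_2^3+2\gamma\beta\,y_2+\gamma\,y_0}{y_1^2}\,.
\]
In the cluster $(y_0,y_1)$, the first two terms involve only negative powers of $y_0$. So the coefficient of $y_0y_1^{-2}$ in $y_4$ is $1-w+w^2$.
\end{proof}

No seed of this algebra is admissible, since $\gamma$ divides every $r_m$. The example does not contradict positivity for cluster algebras, where $\gamma$ would be treated as an element of the coefficient group. It depends on special values of the coefficients, and leaves open the case of non-admissible seeds with independent coefficients.

\end{document}
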